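\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Nn}{\mathbb N}
\newcommand{\Jj}{\mathbb J}
\newcommand{\Ph}{\mathcal P}
\newcommand{\Tr}{\mathcal T}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ll}{\mathcal L}
\newcommand{\im}{{\rm i}}
\newcommand{\be}{{\bf e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\md}[1]{\lfloor #1\rceil}
\newcommand{\Pres}{P^{\rm res}}

\begin{document}

\title{THE OPTIMAL REGULARITY THRESHOLD IN BIRKHOFF NORMAL FORM FOR PDEs}
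\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much Sobolev regularity is needed to put a Hamiltonian
PDE with tame modulus in Birkhoff normal form up to order $r$. If the
small divisors have exponent $\tau$ and the cubic terms are nonresonant,
the threshold is $\sigma+\tau r/2$, where $\sigma$ is the low index in the
tame estimate. Below this value both the normal form and stability for
times $\eps^{-(r+1)}$ can fail. We then consider the cubic Schr\"odinger
equation on $\T^d$, $d\ge2$, with a typical convolution potential whose
coefficients decay like $|j|^{-m}$. Its zero solution is shown to be
unstable in every $H^s$, $s>1$. For $s>d/2$, the escape time of data of size
$\eps$ lies, up to constants, between $\eps^{5-8s/(m+28d)}$ and
$\eps^{-2-8s/m}$. In particular, stability for all polynomial times holds
in no fixed space $H^s$, $s>1$.
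\end{abstract}

\tableofcontents

\section{Introduction}

Normal form methods have been the main source of long time bounds for
small solutions of Hamiltonian PDEs on compact domains since the works of
Bourgain \cite{Bou96}, Bambusi \cite{Bam03} and Bambusi--Gr\'ebert
\cite{BG06}. They give stability in $H^s$ for times $\eps^{-r}$, where
$\eps$ is the size of the datum and $r$ is arbitrary, but only if $s$ is
large in terms of $r$. Numerical experiments have suggested that this
restriction might come from the method alone (see the discussion in
\cite{BeG22}). We show that it belongs to the dynamics, and we find its
optimal form.

\smallskip

Consider a Hamiltonian $H=H_0+P$, where $H_0=\sum_j\omega_j|\xi_j|^2$ and $P$
is at least cubic. One looks for a canonical map $\Tr$ with
\begin{equation}\label{I.1}
H\circ\Tr=H_0+Z+\Rr ,
\end{equation}
where $Z$ is resonant and $\Rr$ is of high order. With finitely many degrees
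of freedom this is always possible. With infinitely many, the divisors
$\omega\cdot k$ accumulate at zero, and dividing by them costs derivatives.
For nonlinearities with tame modulus and divisors of exponent $\alpha$, the
main theorem of \cite{BG06} gives \eqref{I.1} on a ball of radius $R$, with
$X_\Rr=O(R^{r+3/2})$, provided $s\ge2\alpha r^2+2$.

For the same class we obtain $X_\Rr=O(R^{r+2})$ as soon as
\[
s>1+\frac{\alpha r}2 ,
\]
when no cubic term is resonant, and as soon as $s>1+\alpha r$ in general
(theorem \ref{main}). Neither number can be lowered (theorem \ref{opt} and
remark \ref{optres}).

The factor $1/2$ has a simple origin. Once the cubic terms are removed, the
nonlinearity shifts the frequencies by $O(R^2)$ only, so one loss of
derivatives should pay for two orders. This count fails at the second and
at the last step of the iteration. We repair the second step by comparing
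the two divisors which occur in it, and the last one by leaving in the
remainder the terms with divisor below $R^2$.

The same shift is the source of instability. A datum of size $\eps$ can use
its low modes to cancel a divisor of size $\eps^2$ among high modes, and
these then exchange energy as in a resonant system.

\smallskip

This mechanism operates in the standard example
\begin{equation}\label{cubic}
\im u_t=-\Delta u+V*u+|u|^2u ,\qquad x\in\T^d,\quad d\ge2 .
\end{equation}
Given any finite resonant configuration of the equation without potential,
we choose one low mode for each of its points. The amplitudes of these modes
can be adjusted so that a large dilate of the configuration is exactly
resonant for \eqref{cubic}. The cascade of Colliander, Keel, Staffilani,
Takaoka and Tao \cite{CKSTT} then takes place. Thus the origin is unstable in
every $H^s$, $s>1$, for the very potentials to which \cite{BG06} applies
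(theorem \ref{unstable}). A refinement of the normal form shows that the
exponent of the escape time so obtained is nearly optimal (theorem
\ref{two}). We also give an unstable example in dimension one.

\smallskip

The closest earlier stability results are the following. Biasco, Massetti
and Procesi \cite{BMP20} reached times $\eps^{-cs}$ for NLS on the circle,
using the product type Diophantine condition of Bourgain \cite{Bou05}. Liu
and Xiang \cite{LX24} proved an abstract theorem on $\T^d$ with threshold
$s_0+\tau r+(d+1)/2$ and stability time $\eps^{-(r+1)}$. On monomials of zero
momentum their divisor condition is equivalent to ours. Theorem \ref{main}
halves their coefficient of $r$, and its easy case $s>\sigma+\tau r$ is
essentially their argument in the tame modulus class. The idea of charging
the losses to the low modes is already in \cite{BDGS07}. At fixed regularity,
Bernier and Gr\'ebert control the low actions \cite{BeG22}, and the full norm
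for special potentials whose coefficients do not decay \cite{BeG25}.

On the side of instability, the case $V=0$ of \eqref{cubic} is \cite{CKSTT}
(see \cite{Che26} for infinite cascades). Guardia \cite{Gua14} and Giuliani
\cite{Giu23} proved $H^s$ instability for $V\in H^{s_0}$ with $s_0>70s/17$ and
$s_0>2s$ respectively, a range in which the potential is negligible on the
cascade. Whether such a restriction is needed is left open in \cite{Giu23}.
Theorem \ref{unstable} removes it for nonresonant potentials. Yu and Li
\cite{YL26} showed that stability times in Gevrey and ultradifferentiable
classes are sharp, by means of specially built nonlocal Hamiltonians in which
a quartic term cancels a detuning. The example behind theorem \ref{opt} is
of this kind. Using actions to move frequencies is classical in KAM and
stability theory \cite{KP96,Bou00}; here it serves to create resonances.

We do not decide the endpoint $s=s_*$, nor the exact escape exponent for
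\eqref{cubic}. We also do not know whether $s$ must grow with $r$ for the wave
equation or the gauge invariant NLS in dimension one.

\section{Statement of the abstract result}

Let $\Jj$ be a countable set with weights $\w j\ge1$. The basic cases are
$\Jj=\Nn$ with $\w j=j$, and $\Jj=\Z^d$ with $\w j=1+|j|$. Let $\Ph_s$ be the
real Hilbert space of complex sequences with
$\|\xi\|_s^2=\sum\w j^{2s}|\xi_j|^2<\infty$, and $B_s(R)$ its open ball of
radius $R$. We consider
\[
H=H_0+P,\qquad H_0=\sum_j\omega_jI_j,\qquad I_j=|\xi_j|^2,\qquad
\omega_j\in\mathbb R,
\]
with the conventions
\[
(X_H)_j=-\im\,\partial_{\bar\xi_j}H,\qquad
\{F,G\}=-\im\sum_j\big(\partial_{\xi_j}F\,\partial_{\bar\xi_j}G
-\partial_{\bar\xi_j}F\,\partial_{\xi_j}G\big).
\]
Solutions are understood in the sense of Duhamel's formula.

\subsection{Tame modulus}

The \emph{order} of a homogeneous polynomial is its degree minus two. Put
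$z_{(j,+)}=\xi_j$, $z_{(j,-)}=\bar\xi_j$, both of weight $\w j$, and write a
polynomial of order $n\ge1$ as $f=\sum f_{a_0\dots a_{n+1}}z_{a_0}\cdots
z_{a_{n+1}}$ with symmetric coefficients. Its \emph{modulus} $\md f$ is
obtained by taking the absolute values of the coefficients. The associated
symmetric multilinear form is also denoted by $\md f$.

\begin{definition}
Let $\sigma>0$. We write $f\in T_\sigma$ if for all $s\ge\rho>\sigma$ there is
$C$ such that, for all nonnegative sequences $x^0,\dots,x^{n+1}$,
\begin{equation}\label{tame}
\md f(x^0,\dots,x^{n+1})\le C\|x^0\|_{-s}\sum_{l=1}^{n+1}\|x^l\|_s
\prod_{i\ne0,l}\|x^i\|_\rho .
\end{equation}
A family is \emph{bounded} in $T_\sigma$ if these constants are uniform on it.
A sum of homogeneous terms is in $T_\sigma$ if each term is.
\end{definition}

The classes $T_\sigma$ increase with $\sigma$. By duality, \eqref{tame} with
$\rho=1$ is the tame modulus inequality of \cite{BG06}; passing from real to
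complex variables only mixes coordinates of equal weight. Hence the following
hypothesis, with $\sigma=1$, is implied by the one made there.

\begin{itemize}
\item[(H)] $P$ is real and vanishes to third order at $0$. For each $s>\sigma$,
$X_P$ is $C^\infty$ from a neighbourhood of $0$ in $\Ph_s$ to $\Ph_s$. For each
$n\ge1$, the Taylor term $P_n$ of order $n$ belongs to $T_\sigma$.
\end{itemize}

\subsection{The theorem}

For a monomial $M=\prod\xi_j^{p_j}\bar\xi_j^{q_j}$ set $k(M)=p-q$ and
$\Omega_M=\omega\cdot k(M)$. List the weights of its factors, with
multiplicity, in nonincreasing order. The \emph{height} $h(M)$ is the product
of all of them except the first two.

\begin{definition}
Fix $\gamma,\tau>0$. A monomial is \emph{resonant} if
$|\Omega_M|<\gamma h(M)^{-\tau}$. A polynomial is in \emph{normal form} if it
contains only resonant monomials.
\end{definition}

This definition replaces that of \cite{BG06}, which involves a cutoff
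depending on $R$.

\begin{theorem}\label{main}
Assume {\rm(H)}, fix $\gamma,\tau>0$ and an integer $r\ge2$, and put
\[
s_*=\begin{cases}\sigma+\tau r/2&\text{if $P_1$ contains no resonant monomial,}\\
\sigma+\tau r&\text{otherwise.}\end{cases}
\]
There is a real polynomial $Z\in T_{s_*}$ in normal form, with terms of
degrees $3,\dots,r+2$, having the following property. For every $s>s_*$ there
are $R_s,C_s>0$ such that, for $R<R_s$, there is an analytic canonical map
$\Tr_R$, defined together with its inverse on $B_s(R)$, for which
\[
H\circ\Tr_R=H_0+Z+\Rr
\]
and
\begin{equation}\label{est}
\sup_{B_s(R)}\|X_\Rr\|_s\le C_sR^{r+2},\qquad
\sup_{\xi\in B_s(R)}\|\Tr_R^{\pm1}(\xi)-\xi\|_s\le C_sR^2 .
\end{equation}
\end{theorem}

The proof is in section \ref{proof}. To draw dynamical consequences,
introduce the super-actions $J_\lambda=\sum_{\w j=\lambda}I_j$ and the condition

\begin{itemize}
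\item[(NR)] Every resonant monomial of order $1,\dots,r$ Poisson commutes with
all the $J_\lambda$.
\end{itemize}

For $\Jj=\Nn$, the nonresonance condition of \cite{BG06} reads, after a change
of $\gamma$,
\begin{equation}\label{BGNR}
|\omega\cdot k|\ge\gamma\,\mu_3(k)^{-\alpha},\qquad0<|k|\le r+2 .
\end{equation}
Here $|k|=\sum|k_j|$, and $\mu_3(k)$ is the third largest index in $k$, counted
with multiplicity ($\mu_3=1$ if $|k|\le2$). Since $h(M)\ge\mu_3(k(M))$,
\eqref{BGNR} implies (NR) with $\tau=\alpha$.

\begin{corollary}\label{dyn}
Assume {\rm(H)} and {\rm(NR)}, with $r\ge2$, and let $s>\sigma+\tau r/2$. There
are $c,C>0$ such that, if $\eps=\|\xi(0)\|_s$ is small enough, then for
$|t|\le c\,\eps^{-(r+1)}$ the solution exists and
\[
\|\xi(t)\|_s\le2\eps,\qquad
\sum_\lambda\lambda^{2s}|J_\lambda(t)-J_\lambda(0)|\le C(\eps^3+|t|\eps^{r+3}).
\]
\end{corollary}

\begin{proof}
A monomial commuting with all the $J_\lambda$ has even degree, so the first
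case of theorem \ref{main} applies. Take $R=3\eps$ and $\xi'=\Tr_R^{-1}(\xi)$.
The $J_\lambda$ commute with $H_0+Z$. Hence, while $\xi'\in B_s(R)$,
\[
\sum_\lambda\lambda^{2s}\Big|\frac d{dt}J_\lambda(\xi')\Big|
\le2\|\xi'\|_s\|X_\Rr(\xi')\|_s\le C\eps^{r+3}.
\]
As $\|\xi'\|_s^2=\sum\lambda^{2s}J_\lambda(\xi')$, a continuity argument gives
$\|\xi'(t)\|_s\le3\eps/2$ on the stated interval if $c$ is small. The second
bound in \eqref{est} transfers both estimates to $\xi$.
\end{proof}

\begin{theorem}\label{opt}
Let $\Jj=\Nn$, $\sigma,\tau>0$ and $r\ge2$. There is a Hamiltonian satisfying
{\rm(H)}, and \eqref{BGNR} with $\alpha=\tau$, with the following property. For
every $s>\sigma$ there is a sequence of solutions with $\eps=\|\xi(0)\|_s\to0$
and
\[
\|\xi(t)\|_s>2\eps\quad\text{for some }\ 0<t\le C\eps^{-1-2(s-\sigma)/\tau}.
\]
In particular the conclusions of theorem \ref{main} and corollary \ref{dyn}
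fail for every $s\in(\sigma,\sigma+\tau r/2)$.
\end{theorem}

The example is given in section \ref{example}.

\section{Applications}

\subsection{Equations with Dirichlet boundary conditions}

For the one dimensional wave and Schr\"odinger equations with Dirichlet
conditions treated in \cite{BG06}, hypothesis (H) with $\sigma=1$ and
\eqref{BGNR} are verified there for almost all values of the parameters.
Corollary \ref{dyn} therefore applies to them, with the same $\alpha$, for
$s>1+\alpha r/2$.

\subsection{NLS on the torus}

Consider
\begin{equation}\label{nls}
\im u_t=-\Delta u+V*u+\partial_{\bar u}g(x,u,\bar u),\qquad x\in\T^d,
\end{equation}
where $g$ is real, smooth, and vanishes to third order at $u=0$. We identify
$u=\sum\xi_je^{\im j\cdot x}$ with $\xi$. Then $P=(2\pi)^{-d}\int g\,dx$ and
$\omega_j=|j|^2+v_j$, where $V*e^{\im j\cdot x}=v_je^{\im j\cdot x}$ with $v_j$
real. The Taylor coefficients of $P$ decay rapidly in the momentum
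$\sum k_jj$ of the monomial. So Young's inequality and the embedding
$\Ph_\rho\subset\ell^1$, $\rho>d/2$, give (H) with $\sigma=d/2$.

As in \cite{BG06}, ``almost every $V$'' refers to the law
\begin{equation}\label{law}
v_j=x_j\w j^{-m},\qquad x_j\text{ independent and uniform in }[-A,A],
\end{equation}
with fixed $A>0$ and $m>d/2$. Let $T_{s,K}(\eps)$ be the supremum of the times
$T$ such that every solution with $\|u(0)\|_s\le\eps$ exists and satisfies
$\|u(t)\|_s\le K\eps$ for $|t|\le T$.

\begin{theorem}\label{general}
For almost every $V$ the following holds for all $g$. If $r\ge2$ and
$s>d/2+(m+7d)r/2$, then $T_{s,2}(\eps)\ge c\,\eps^{-(r+1)}$ for small $\eps$.
\end{theorem}

The next statement needs no randomness, and allows any power decay.

\begin{theorem}\label{unstable}
Let $d\ge2$ and $m>0$. Assume that $|v_j|\le C\w j^{-m}$ and that the numbers
$1$ and $v_j$, $j\in\Z^d$, are linearly independent over $\mathbb Q$. For every
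$s>1$ and $K>1$ there is $C_{s,K}$ such that, for every $\eps\in(0,1]$, equation
\eqref{cubic} has a smooth solution with
\[
\|u(0)\|_s\le\eps,\qquad\|u(T)\|_s>K\eps,\qquad
0<T\le C_{s,K}\,\eps^{-2-8s/m}.
\]
In particular (take $K=\eps^{-2}$) the origin is unstable in $H^s$.
\end{theorem}

\begin{theorem}\label{two}
Let $d\ge2$. For almost every $V$, every $s>d/2$ and every $K\ge2$, there are
$c,C>0$ such that equation \eqref{cubic} satisfies, for small $\eps$,
\[
c\,\eps^{\,5-\frac{8s}{m+28d}}\le T_{s,K}(\eps)\le C\eps^{-2-\frac{8s}m}.
\]
\end{theorem}

The exponent thus grows linearly in $s$, and the ratio of the two slopes tends
to $1$ as $m\to\infty$. Linear growth cannot be improved in dimension one
either.

\begin{theorem}\label{oned}
Let $d=1$ and $g=\frac\beta2|u|^4+u^3\bar u+u\bar u^3$, where $\beta>0$ is a
sufficiently small absolute constant. For almost every $V$ and every $s\ge10$,
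$T_{s,2}(\eps)\le C\eps^{-2-4s/m}$ for small $\eps$.
\end{theorem}

The lower bounds are proved in section \ref{nonres} and the upper bounds in
section \ref{constr}.

\section{Proof of the Normal Form Theorem}\label{proof}

\subsection{Operations on the classes $T_\sigma$}

For $f=\sum f_MM$, write $f\prec g$ if $|f_M|\le C|g_M|$ for all $M$, and put
\[
h^tf=\sum_Mh(M)^tf_MM,\qquad
[f,g]=\sum_j\big(\partial_{\xi_j}\md f\,\partial_{\bar\xi_j}\md g
+\partial_{\bar\xi_j}\md f\,\partial_{\xi_j}\md g\big).
\]
Clearly $\{f,g\}\prec[f,g]$, and $f\prec g\in T_\rho$ implies $f\in T_\rho$. If
$f\in T_\rho$ and $s>\rho$, then $X_f$ is a bounded polynomial map of $\Ph_s$.
The next two lemmas are proved in appendix \ref{app}; the first is a variant
of the bracket estimate of \cite{BG06}.

\begin{lemma}\label{bracket}
If $f,g\in T_\rho$, then $[f,g]\in T_\rho$.
\end{lemma}

\begin{lemma}\label{height}
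If $f\in T_\rho$ and $t\ge0$, then $h^tf\in T_{\rho+t}$.
\end{lemma}

If $F$ contains no resonant monomial, set
$\Ll F=\sum\im\,\Omega_M^{-1}F_MM$. This is real when $F$ is, and
\begin{equation}\label{homol}
\{H_0,\Ll F\}=-F,\qquad\Ll F\prec h^\tau F .
\end{equation}
Let $\Phi^t_\chi$ be the flow of $\chi=\Ll F$. If $X_\chi$ and $X_F$ are bounded
on $\Ph_s$, then near the origin
\begin{equation}\label{H0}
H_0\circ\Phi^1_\chi=H_0-\int_0^1F\circ\Phi^t_\chi\,dt .
\end{equation}

\begin{remark}
Since $H_0$ is unbounded, \eqref{H0} is taken as the definition of its left
side. It gives the correct conjugacy of solutions. Indeed, if $U_t$ is the
linear flow, then $\partial_t(\chi\circ U_t)=F\circ U_t$. So the vector field of
$\chi\circ U_t$, and its time one map $U_{-t}\Phi^1_\chi U_t$, are $C^1$ in
$(t,\xi)$, and the chain rule applies to $U_{-t}\xi(t)$.
\end{remark}

\subsection{The iteration}\label{iteration}

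Put $H^{(0)}=H$. Given $H^{(n-1)}$, let $f_n$ be its term of order $n$ and
$Z_n$ the resonant part of $f_n$. Define
\begin{equation}\label{lie}
\chi_n=\Ll(f_n-Z_n),\qquad
H^{(n)}=\sum_{l\ge0}\frac1{l!}\,{\rm ad}_{\chi_n}^lH^{(n-1)},
\end{equation}
where ${\rm ad}_\chi G=\{G,\chi\}$. Orders add under brackets, so this is a
well defined formal series. It begins with $H_0+Z_1+\dots+Z_n$. We abbreviate
$H^{(n)}-H_0\in T_\rho$ to $H^{(n)}\in T_\rho$. By \eqref{homol} and lemma
\ref{bracket},
\begin{equation}\label{stable}
H^{(n-1)},\chi_n\in T_\rho\quad\Longrightarrow\quad H^{(n)}\in T_\rho .
\end{equation}

If $\chi_1,\dots,\chi_n,H^{(n)}\in T_\rho$ and $s>\rho$, then $H^{(n)}$ is the
Taylor series of $H\circ\Phi^1_{\chi_1}\circ\dots\circ\Phi^1_{\chi_n}$, which we
denote by the same symbol. By \eqref{H0}, $H^{(n)}-H_0$ has a smooth vector
field near $0$ in $\Ph_s$. By Taylor's formula, what remains after removing the
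terms of order at most $l$ has a vector field which is $O(\|\xi\|_s^{l+2})$.

Lemma \ref{height}, \eqref{homol} and \eqref{stable} give inductively
$\chi_n,H^{(n)}\in T_{\sigma+n\tau}$. With $n=r$ this proves the second case of
theorem \ref{main}. The first case rests on a better count.

\begin{proposition}[Iterative lemma]\label{iter}
Assume $Z_1=0$ and put $\sigma_n=\sigma+n\tau/2$. Then
$\chi_n,H^{(n)}\in T_{\sigma_{n+1}}$ for all $n\ge1$. Moreover, for $n\ge2$,
\begin{equation}\label{split}
f_n-Z_n=F_n+F_n',\qquad F_n\in T_{\sigma_{n-1}},\qquad
F'_n,\ \Ll F_n'\in T_{\sigma_n},
\end{equation}
where $F_n$ and $F'_n$ are real and contain no resonant monomial.
\end{proposition}

\begin{proof}
For $n=1$ the claim is already known, since $\sigma_2=\sigma+\tau$. For
$n\ge2$, \eqref{split} and lemma \ref{height} give $\chi_n\in T_{\sigma_{n+1}}$,
and then \eqref{stable} gives $H^{(n)}\in T_{\sigma_{n+1}}$. So it is enough to
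prove \eqref{split} at rank $n$, assuming the proposition at lower ranks.

Let $n\ge3$. The series $H^{(n-2)}$ has no term of order $1$, and
${\rm ad}^2_{\chi_{n-1}}H_0$ has order $2n-2>n$. Hence $H^{(n-1)}$ and
$H^{(n-2)}$ have the same term of order $n$. Thus $f_n\in T_{\sigma_{n-1}}$, and
we take $F'_n=0$.

Let $n=2$ and write $P_1=\sum c_MM$. Then
\[
f_2=P_2+\frac12\{P_1,\chi_1\}
=P_2+\frac\im2\sum_{M,M'}\frac{c_Mc_{M'}}{\Omega_{M'}}\{M,M'\}.
\]
For the pairs with $|\Omega_M|\le2|\Omega_{M'}|$ we have
\[
|\Omega_{M'}|^{-1}\le\sqrt2\,|\Omega_M\Omega_{M'}|^{-1/2}
\le C\,h(M)^{\tau/2}h(M')^{\tau/2}.
\]
Their contribution is therefore
$\prec[h^{\tau/2}P_1,h^{\tau/2}P_1]\in T_{\sigma_1}$. Let $F_2$ be the
nonresonant part of the sum of this contribution and $P_2$.

Let $F'_2$ be the nonresonant part of the contribution of the other pairs.
For such a pair, every monomial of $\{M,M'\}$ has divisor
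$\Omega_M+\Omega_{M'}$, whose modulus is at least $|\Omega_M|/2$. Hence
\[
F_2'\prec[P_1,\chi_1],\qquad\Ll F_2'\prec[\chi_1,\chi_1],
\]
and both belong to $T_{\sigma_2}$. The two sets of pairs are invariant under
complex conjugation, so $F_2$ and $F_2'$ are real.
\end{proof}

\subsection{The last step}

Assume $Z_1=0$ and $s>\sigma_r=s_*$, and put $Z=Z_2+\dots+Z_r$. By proposition
\ref{iter}, the generators $\chi_1,\dots,\chi_{r-1}$ and $H^{(r-1)}$ are in
$T_{\sigma_r}$. So $Z\in T_{\sigma_r}$ and
\[
H^{(r-1)}=H_0+Z+F_r+F_r'+\Rr',\qquad\|X_{\Rr'}(\xi)\|_s\le C\|\xi\|_s^{r+2}.
\]
The generator $\chi_r$ may be unbounded on $\Ph_s$, so we truncate it. For
$R\le1$ write $F_r=F^\flat+F^\sharp$, where $F^\flat$ collects the monomials with
$|\Omega_M|<R^2$. On the monomials of $F_r$ we have
$|\Omega_M|^{-1/2}\le Ch(M)^{\tau/2}$. Therefore, uniformly in $R$,
\[
R^{-1}F^\flat\prec h^{\tau/2}F_r,\qquad R\,\Ll F^\sharp\prec h^{\tau/2}F_r,
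\]
and $h^{\tau/2}F_r\in T_{\sigma_r}$. Set $F=F^\sharp+F'_r$ and $\chi=\Ll F$. The
families $R^{-1}F^\flat$, $R\chi$ and $F$ are bounded in $T_{\sigma_r}$. On
$B_s(4R)$ this gives
\begin{equation}\label{last}
\|X_{F^\flat}\|_s\le CR^{r+2},\qquad\|X_\chi\|_s\le CR^r,\qquad
\|DX_\chi\|\le CR^{r-1}.
\end{equation}
As $r\ge2$, for small $R$ and $|t|\le1$ the flow $\Phi^t=\Phi^t_\chi$ is defined
on $B_s(3R)$. It moves points by $O(R^2)$, and $D\Phi^t={\rm Id}+O(R)$. By
\eqref{H0} and an integration by parts,
$H^{(r-1)}\circ\Phi^1=H_0+Z+\Rr$ with
\[
\Rr=(F^\flat+\Rr')\circ\Phi^1+\int_0^1\{Z+tF,\chi\}\circ\Phi^t\,dt .
\]
The terms of $Z+tF$ have degree at least four. So by \eqref{last} the vector
field of $\{Z+tF,\chi\}$, which is a commutator, is $O(R^{r+2})$. Since
$X_{G\circ\Phi^t}=(D\Phi^t)^{-1}X_G\circ\Phi^t$, both bounds \eqref{est} hold for
$\Tr_R=\Phi^1_{\chi_1}\circ\dots\circ\Phi^1_{\chi_{r-1}}\circ\Phi^1$. This proves
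theorem \ref{main}.\qed

\section{Verification of the Nonresonance Properties}\label{nonres}

\subsection{Frequencies of NLS}

In this section $\omega_j=|j|^2+v_j$, $j\in\Z^d$, and $\be_j$ denotes a unit
vector of $\Z^{\Z^d}$. The first lemma is a qualitative form of the strong
nonresonance condition of \cite{BeG22}.

\begin{lemma}\label{soft}
Assume that $v_j\to0$ as $|j|\to\infty$, and that $1$ and the $v_j$ are linearly
independent over $\mathbb Q$. Let $E\subset\Z^d$ be finite and $n\ge1$. Then
$|\omega\cdot k|$ is bounded away from zero on the set of those $k$ with
$|k|\le n$ for which $k|_E\ne0$ or $\sum k_j|j|^2\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\omega\cdot k\to0$ along a sequence in this set. After
extraction, $k=k'+k''$, where $k'$ is fixed and the support of $k''$ goes to
infinity. The integer $q=\sum k_j|j|^2$ is bounded, so we may take it constant.
In the limit $q+v\cdot k'=0$, whence $q=0$ and $k'=0$. Then $k|_E=0$ eventually,
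a contradiction.
\end{proof}

Write $k=\sum_{i=1}^p\pm\be_{l_i}$ with $p=|k|$ and
$\w{l_1}\ge\dots\ge\w{l_p}$. Put $\mu(k)=\w{l_p}$ and
$h(k)=\prod_{i\ge3}\w{l_i}$. Note that $h(M)\ge h(k(M))$.

\begin{proposition}\label{dioph}
For almost every $V$ and every $n$ there is $\gamma>0$ such that
\begin{equation}\label{divisor}
|\omega\cdot k|\ge\gamma\,\mu(k)^{-m}h(k)^{-7d},\qquad3\le|k|\le n,
\end{equation}
and $|\omega\cdot k|\ge\gamma$ for $1\le|k|\le2$, unless $k=\be_j-\be_l$ with
$|j|=|l|$.
\end{proposition}

\begin{proof}
Almost surely $1$ and the $v_j$ are linearly independent over $\mathbb Q$. So
the second assertion is lemma \ref{soft} with $E=\{0\}$.

For the first, fix $a$ with $d<a<\min(2m,7d)$. Write $\mu=\mu(k)$, $h=h(k)$ and
$k'=\sum_{i\ge3}\pm\be_{l_i}$. The entry of $k$ at $l_p$ is a nonzero integer.
Integrating first in $x_{l_p}$, we get
\begin{equation}\label{prob}
{\rm Prob}\big({\rm dist}(v\cdot k,\Z)<\eta\mu^{-m}\big)\le C\eta,\qquad\eta>0,
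\end{equation}
and the same bound holds for $k'$. Since $\sum_{k'}h^{-a}<\infty$, the
Borel--Cantelli lemma gives almost surely a $\gamma_1>0$ with
${\rm dist}(v\cdot k',\Z)\ge\gamma_1\mu^{-m}h^{-a}$ for all $k'$.

If $\w{l_2}^m\ge4A\gamma_1^{-1}\mu^mh^a$, then $|v_{l_1}|+|v_{l_2}|$ is at most
half of this lower bound, and \eqref{divisor} follows. Otherwise
$\w{l_2}\le Ch^{1+a/m}$, because $\mu\le h$. We may also assume
$|\omega\cdot k|\le1$, which forces $\w{l_1}\le C\w{l_2}$. So there is an integer
$L$, depending on $V$, such that only the $k$ with $\w{l_1}\le Lh^{1+a/m}$
remain.

For fixed $L$ and $k'$ there are $O(h^{2d+2ad/m})$ such $k$. As $a<2m$, the sum
of $h^{-7d}$ over all of them and over all $k'$ converges. Apply \eqref{prob}
and the Borel--Cantelli lemma for each $L\in\Nn$ to conclude.
\end{proof}

\noindent{\it Proof of theorem \ref{general}.} Since $\mu(k)\le h(k)$ for
$|k|\ge3$, proposition \ref{dioph} gives (NR) with $\tau=m+7d$. Apply corollary
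\ref{dyn}.\qed

\subsection{The lower bound for the cubic equation}

We prove the left inequality of theorem \ref{two}. For \eqref{cubic}, every
monomial produced by the iteration has $\sum k_j=0$ and $\sum k_jj=0$. In
particular only even orders occur, and $k\ne0$ implies $|k|\ge4$, hence
$\mu(k)^2\le h(k)$. Take $\tau=m/2+7d$ and $\gamma$ small. By \eqref{divisor}, up
to any prescribed order the resonant monomials which occur are exactly those
with $k=0$. Thus the $Z_n$ depend only on the actions, and
\[
Z_2=\|u\|_0^4-\frac12\sum_jI_j^2 .
\]

Put $\rho_n=d/2+n(m+28d)/8$. We claim that for even $n\ge2$
\begin{equation}\label{claim}
f_n\in T_{\rho_n},\qquad\chi_n,H^{(n)}\in T_{\rho_{n+4}} .
\end{equation}
Since $\rho_{n+4}-\rho_n\ge\tau$, only the first inclusion needs proof. It holds
for $n=2$. It holds for $n=4$ because $H^{(2)}\in T_{d/2+\tau}\subset T_{\rho_4}$.

For $n\ge4$, \eqref{lie} shows that $f_{n+2}$ is the sum of $\{Z_2,\chi_n\}$ and
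of a term of $H^{(n-2)}$. The latter is in $T_{\rho_{n+2}}$ by induction. As
$\|u\|_0^2$ commutes with $\chi_n$, the former equals, up to sign,
\[
\sum_M\frac{(f_n-Z_n)_M}{\Omega_M}\,M\sum_jk_j(M)I_j .
\]
Whenever $k_j\ne0$ we have $\mu(k)\le\w j$, so
$|\Omega_M|^{-1}\le C\w j^mh(M)^{7d}$ by \eqref{divisor}. Hence
\[
\{Z_2,\chi_n\}\prec[W,h^{7d}f_n],\qquad W=\sum_j\w j^mI_j^2 .
\]
Now $W\in T_{m/2}$ and $h^{7d}f_n\in T_{\rho_n+7d}$. Both classes are contained
in $T_{\rho_{n+2}}$, and \eqref{claim} follows.

If $s>\rho_{n+4}$, then $H^{(n)}$ is a function of the actions plus a remainder
with vector field $O(\|u\|_s^{n+3})$. The proof of corollary \ref{dyn} gives
$T_{s,2}(\eps)\ge c\eps^{-(n+2)}$. For the largest such even $n$ we have
$\rho_{n+6}\ge s$, so $n+2\ge8s/(m+28d)-5$. If there is no such $n\ge2$, then
$8s/(m+28d)-5\le2$, and the elementary bound $T_{s,2}(\eps)\ge c\eps^{-2}$
suffices.\qed

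\section{Construction of Unstable Solutions}\label{constr}

\subsection{Proof of theorem \ref{opt}}\label{example}

Let $B=10(r+2)$. Take an integer $L$ with $L^\sigma\ge6$ and
$L^{2\tau}\ge2(r+2)$. For $n\ge1$ put $b_n=L^{2n}$, $c_n=L^{2n+1}$ and
$\nu_n=b_n^{-\tau}$. Define $\omega_{c_n}=2B^{b_n}+\nu_n$, and $\omega_j=B^j$ for
all other $j$. Let
\[
P=\sum_{n\ge1}\Big(b_n^\sigma\big(\xi_{b_n}^2\bar\xi_{c_n}
+\bar\xi_{b_n}^2\xi_{c_n}\big)-|\xi_1|^2|\xi_{c_n}|^2\Big).
\]
Since $c_n/b_n$ is constant, (H) follows from the Cauchy--Schwarz inequality.

To check \eqref{BGNR}, write
$\omega\cdot k=\sum k_j'B^j+\sum k_{c_n}\nu_n$. Here $k'_{b_n}=k_{b_n}+2k_{c_n}$,
$k'_{c_n}=0$, and $k'_j=k_j$ otherwise, so that $|k'|\le2(r+2)$. If $k'\ne0$, the
first sum has modulus at least $4B/5$ and the second at most $r+2$. If $k'=0$,
let $n$ be the least index with $k_{c_n}\ne0$. Then
$|\omega\cdot k|\ge\nu_n/2$, while $k_{b_n}=-2k_{c_n}$ gives $\mu_3(k)\ge b_n$.
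This proves \eqref{BGNR}.

Fix $n$ and drop it from the notation. The modes $1,b,c$ span an invariant
subspace, on which $I_1$ is conserved. Choose $I_1=\nu$ and
$\delta=\nu^{1/2}b^{-s}$, and set
\[
\xi_b=\delta\,x\,e^{-\im\omega_bt},\qquad\xi_c=-\im\delta\,y\,e^{-2\im\omega_bt}.
\]
The equations become $\dot x=-2b^\sigma\delta xy$ and $\dot y=b^\sigma\delta x^2$.
The solution with $(x,y)(0)=(1,0)$ has $\eps^2=2\nu$ and
$y=2^{-1/2}\tanh(\sqrt2\,b^\sigma\delta t)$. At the time
\[
t=(b^\sigma\delta)^{-1}=\nu^{-1/2-(s-\sigma)/\tau}
\]
we have $y>1/2$, and so $\|\xi(t)\|_s\ge L^s\nu^{1/2}/2>2\eps$.\qed

\begin{remark}\label{optres}
The second value of $s_*$ is optimal as well. Put $\omega_1=0$ and replace
$|\xi_1|^2$ by ${\rm Re}\,\xi_1$ in $P$. For small $\gamma$, the resonant
monomials of order at most $r$ commute with all $I_j$, $j\ge2$. So the conclusion
of theorem \ref{main} bounds the variation of $\sum_{j\ge2}j^{2s}I_j$ in
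$B_s(R/2)$ by $C(R^3+tR^{r+3})$. Now ${\rm Re}\,\xi_1$ is conserved. The solution
above, with $\xi_1(0)=\nu$ and $\delta=\nu b^{-s}$, stays in a ball of radius
$C\nu$ up to the time $\nu^{-1-(s-\sigma)/\tau}$. By then the sum has changed by
more than $\nu^2$. This forces $s\ge\sigma+\tau r$.
\end{remark}

\subsection{A normal form adapted to finitely many modes}

In the rest of the section $g=g(u,\bar u)$ is a real homogeneous quartic
polynomial, and $V$ satisfies the hypotheses of lemma \ref{soft}. Fix
$s,\kappa>0$, an integer $r$ with
\begin{equation}\label{rr}
r\min(1,\kappa s)\ge4(1+\kappa s),
\end{equation}
and a finite set $E\subset\Z^d$ containing $0$. Call a monomial \emph{slow} if
$k|_E=0$ and $\sum k_j|j|^2=0$. Let $\Pres$ be the part of $P$ made of the
monomials with $\sum k_j|j|^2=0$.

Consider the polynomials with bounded coefficients whose monomials have zero
momentum. This class is closed under Poisson brackets, because the momentum
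determines the contracted index. By Young's inequality, an element $f$ of
order $n$ satisfies
\[
\|X_f(\xi)\|_{\ell^1}\le C\|\xi\|_{\ell^1}^{n+1},\qquad
\|X_f(\xi)\|_{s'}\le C_{s'}\|\xi\|^n_{\ell^1}\|\xi\|_{s'}\quad(s'\ge0).
\]
Perform $r$ steps of the iteration \eqref{lie}, with ``slow'' in place of
``resonant''. By lemma \ref{soft} the divisors are bounded below, so all terms
stay in this class. Only even orders occur. We obtain a canonical map $\Tr$ near
$0$ in $\ell^1$ with $H\circ\Tr=H_0+Z+\Rr$, where $Z$ is slow and
\begin{equation}\label{ell1}
\|X_\Rr(\xi)\|_{\ell^1}\le C\|\xi\|^{r+2}_{\ell^1},\qquad
\|\Tr^{\pm1}(\xi)-\xi\|_{s'}\le C_{s'}\|\xi\|_{\ell^1}^2\|\xi\|_{s'} .
\end{equation}
The second bound follows from Gronwall's inequality along the flows of the
generators. It requires no smallness of $\|\xi\|_{s'}$.

Write $I=(I_e)_{e\in E}$ and $w=(\xi_J)_{J\notin E}$. A slow monomial of even
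degree is a product of actions $I_e$ and of a slow monomial of even degree in
$w$. If the latter is quadratic and has zero momentum, it is $|w_J|^2$, since
$w_Jw_{-J}$ is not slow for $J\ne0$. Hence
\begin{equation}\label{Z}
Z=Z^0(I)+\sum_{J\notin E}\theta_J(I)|w_J|^2+\Pres(w)+Z'(I,w).
\end{equation}
Here the $\theta_J$ are real polynomials with coefficients bounded uniformly in
$J$. Each monomial of $Z'$ has degree at least four in $w$ and total degree at
least six.

\subsection{The approximation lemma}

Call a finite set $\Lambda\subset\Z^d\setminus\{0\}$ \emph{closed} if no monomial
of $\Pres$ has exactly three of its four factors indexed in $\Lambda$. By
conservation of momentum, $N\Lambda$ is then closed for all $N\in\Nn$. Fix a
closed $\Lambda$ and a solution $b(t)$, $0\le t\le T_0$, of
\begin{equation}\label{res}
\im\dot b_j=\partial_{\bar b_j}\Pres(b),
\end{equation}
supported in $\Lambda$. Put $|b|_s^2=\sum|j|^{2s}|b_j|^2$. Using the scaling
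$b\mapsto cb(c^2t)$, we assume $|b(0)|_s=1$.

We say that $I^*\in[0,\infty)^E$ is \emph{tuned} to $N$ if the numbers
\[
\lambda_j=v_{Nj}+\theta_{Nj}(I^*),\qquad j\in\Lambda,
\]
satisfy $\sum k_j\lambda_j=0$ for every monomial of $\Pres$ supported in
$\Lambda$.

\begin{lemma}\label{approx}
Assume $|b(T_0)|_s\ge1$. For every $C_0$ there is $c_0>0$ with the following
property. Let $0<\eps\le1$ and $0<a\le c_0\eps$, and let $I^*$ be tuned to $N$,
with
\[
|I^*|\le C_0a^2,\qquad a^{-\kappa}\le N\le C_0a^{-\kappa}.
\]
Then \eqref{nls} has a smooth solution with
\[
\|u(0)\|_s\le\eps,\qquad\|u(T)\|_s\ge\frac\eps8\,|b(T_0)|_s,\qquad
T=16\,T_0\,\eps^{-2}N^{2s}.
\]
\end{lemma}

\begin{proof}
Constants below do not depend on $\eps,a,N,I^*$. For small $c_0$, $N\Lambda$ is
disjoint from $E$. Put $\delta=\eps N^{-s}/4$ and $\eta=a+\delta$, so that
$T=T_0\delta^{-2}$. We have $\eta\le2a^{\min(1,\kappa s)}$ and
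$\delta\ge c\,a^{1+\kappa s}$. Hence \eqref{rr} gives $\eta^r\le C\delta^4$.

Define $\tilde w$, supported in $N\Lambda$, by
\[
\tilde w_{Nj}(t)=\delta\,b_j(\delta^2t)\,e^{-\im(N^2|j|^2+\lambda_j)t}.
\]
Since $N\Lambda$ is closed and $I^*$ is tuned, $\tilde w$ is an exact solution of
\begin{equation}\label{model}
\im\dot w_J=\big(\omega_J+\theta_J(I^*)\big)w_J+\partial_{\bar w_J}\Pres(w),
\qquad J\notin E .
\end{equation}
Let $\xi(t)$ be the solution of the system $H_0+Z+\Rr$ with
$\xi_e(0)=(I_e^*)^{1/2}$ for $e\in E$ and $w(0)=\tilde w(0)$. Consider the times
$t\le T$ up to which
\begin{equation}\label{boot}
|I-I^*|\le\eta^2,\qquad\|w-\tilde w\|_{\ell^1}\le\delta .
\end{equation}
For such times $\|\xi\|_{\ell^1}\le C\eta$ and $\|w\|_{\ell^1}\le C\delta$. The
$I_e$ commute with $H_0+Z$, so \eqref{ell1} gives
\[
|I-I^*|\le CT\eta^{r+3}\le C\eta^3\delta^2 .
\]
By \eqref{Z}, $w$ therefore solves \eqref{model} up to an error whose $\ell^1$
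norm is at most
\[
C\big(|I-I^*|\delta+\eta^2\delta^3+\eta^{r+2}\big)\le C\eta^2\delta^3 .
\]
The linear part of \eqref{model} generates isometries of $\ell^1$, and the cubic
part has Lipschitz constant $C\delta^2$ on the region considered. Since
$\delta^2T=T_0$, Gronwall's inequality yields
$\|w-\tilde w\|_{\ell^1}\le C\eta^2\delta$. For small $c_0$ these bounds improve
on \eqref{boot}, so they hold up to time $T$.

Looking only at the modes in $E\cup N\Lambda$, we get for small $c_0$
\[
\|\xi(0)\|_s\le Ca+\frac\eps3,\qquad
\|\xi(T)\|_s\ge\frac\eps4\big(|b(T_0)|_s-C\eta^2\big).
\]
Put $u=\Tr(\xi)$. By \eqref{ell1}, $u(0)$ is smooth. The solution stays smooth
because it is bounded in $\ell^1$. Again by \eqref{ell1},
$\|u\|_s=(1+O(\eta^2))\|\xi\|_s$, and the lemma follows.
\end{proof}

\subsection{The cubic equation}

We prove theorem \ref{unstable}, and with it the right inequality of theorem
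\ref{two}. By considering functions of $x_1,x_2$ only, we may assume $d=2$. Here
\[
P=\frac12\sum_{j_1-j_2+j_3-j_4=0}\xi_{j_1}\bar\xi_{j_2}\xi_{j_3}\bar\xi_{j_4},
\]
and $\Pres$ is the sum over the quadruples which form a possibly degenerate
rectangle. We use the following result, which is the combination of
Propositions 2.1 and 2.2 of \cite{CKSTT}. The resonant system there differs
from \eqref{res} by complex conjugation and a gauge factor.

\begin{theorem}[\cite{CKSTT}]
For every $s>1$ and $K'>1$ there are a finite closed set $\Lambda\subset\Z^2$, a
solution $b$ of \eqref{res} supported in $\Lambda$, and $T_0>0$ such that
$|b(T_0)|_s>K'|b(0)|_s$.
\end{theorem}

Take $K'=8K$. Translations and dilations preserve rectangles, so we may replace
$\Lambda$ by $L\Lambda+q$. Choose $q\in\Z^2$ parallel to no difference of two
distinct points of $\Lambda$, and then $L$ large. The growth inequality persists,
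$0\notin\Lambda$, and
\begin{equation}\label{generic}
\det(j'-j'',j)\ne0\qquad\text{for all }j,j',j''\in\Lambda\text{ with }j'\ne j''.
\end{equation}
Let $j^\perp$ be the rotation of $j$ by a right angle. Since $v_0\ne0$, a further
dilation ensures that
\begin{equation}\label{far}
|v_{j^\perp}|<|v_0|<|j|^2,\qquad j\in\Lambda .
\end{equation}
We take $\kappa=4/m$ and
\[
E=\{0\}\cup\{j^\perp:\ j\in\Lambda\}.
\]
By \eqref{generic}, for $j\in\Lambda$ and distinct $e,e'\in E$,
\begin{equation}\label{perp}
(e-e')\cdot j=0\quad\Longleftrightarrow\quad\{e,e'\}=\{0,j^\perp\}.
\end{equation}
The next lemma says that the mode $j^\perp$ acts on the frequency of $Nj$, and
to leading order on no other frequency of $N\Lambda$, apart from a shift common
to all of them.

\begin{lemma}\label{shift}
For $j\in\Lambda$, $|I|\le1$ and $N\to\infty$,
\[
\theta_{Nj}(I)=2\sum_{e\in E}I_e+\Gamma_jI_0I_{j^\perp}+o(1)|I|^2+O(|I|^3),
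\]
where the constants $\Gamma_j$ are nonzero and all have the same sign.
\end{lemma}

\begin{proof}
The linear term is read off from $P$. The quadratic term comes from $Z_4$, which
is the slow part of
\[
f_4=\{Z_2,\chi_2\}+\tfrac12\{P-Z_2,\chi_2\}.
\]
We need the monomials with $k=0$. The first bracket has none, since it pairs a
slow monomial with one which is not slow. A monomial of $P$ with $k\ne0$ has
$|k|=4$, so it is determined by $k$. In the second bracket only the pairs
$M,\bar M$ therefore contribute. For $f=c(M+\bar M)$ with $c$ real, one computes
\[
\tfrac12\{f,\Ll f\}=-\frac{c^2}{\Omega_M}\sum_lk_l(M)\,\partial_{I_l}|M|^2 .
\]
Let $J=Nj$. A term $I_JI_eI_{e'}$ with $e,e'\in E$ arises only if the indices of
$M$ are $J,e,e'$ and a fourth index $l$. Up to conjugation there are two cases.

If $M=\xi_J\xi_l\bar\xi_e\bar\xi_{e'}$, then $l=e+e'-J$ and
$\Omega_M=2|J|^2+O(N)$. The contribution is $O(N^{-2})$.

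If $M=\xi_J\xi_e\bar\xi_{e'}\bar\xi_l$, then $e\ne e'$, $l=J+e-e'$ and $c=2$. The
contribution is $4/\Omega_M$, where
\[
\Omega_M=-2Nj\cdot(e-e')+|e|^2-|e'|^2-|e-e'|^2+v_e-v_{e'}+o(1).
\]
By \eqref{perp} it tends to zero unless $(e,e')$ is $(j^\perp,0)$ or
$(0,j^\perp)$. With $D=v_{j^\perp}-v_0$, these two terms give in the limit
\[
\Gamma_j=\frac4D-\frac4{2|j|^2+D}=\frac{8|j|^2}{D\,(2|j|^2+D)} .
\]
By \eqref{far}, this has the sign of $-v_0$.
\end{proof}

We can now tune the actions. Let $\varsigma=\pm1$ be the common sign of the
$\Gamma_j$. For small $a>0$ put $N=\lceil A_0a^{-4/m}\rceil$, with $A_0\ge1$ so
large that $|v_{Nj}|\le a^4/4$ for $j\in\Lambda$. Set $I^*_0=a^2$ and
$I^*_{j^\perp}=a^2y_j$, where $y$ ranges over the box
\[
Q=\prod_{j\in\Lambda}\Big[\frac1{2|\Gamma_j|},\frac3{2|\Gamma_j|}\Big].
\]
By lemma \ref{shift},
\[
\lambda_j=2\sum_eI^*_e+a^4\big(\Gamma_jy_j+\varrho_j(y)\big),
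\]
where $\varrho_j$ is continuous and $|\varrho_j|\le1/2$ on $Q$ if $a$ is small. The
map $y\mapsto\big((\varsigma-\varrho_j(y))/\Gamma_j\big)_j$ sends $Q$ into itself,
so it has a fixed point by Brouwer's theorem. At this point all the $\lambda_j$
are equal. Every monomial of $\Pres$ has $\sum k_j=0$, so $I^*$ is tuned to $N$.

Apply lemma \ref{approx} with $a=c\eps$, where $c$ is small and independent of
$\eps\in(0,1]$. It gives a solution with $\|u(0)\|_s\le\eps$ and
$\|u(T)\|_s>K\eps$, where $T\le C\eps^{-2}N^{2s}\le C\eps^{-2-8s/m}$.\qed

\subsection{An equation in dimension one}

We prove theorem \ref{oned}, taking $E=\{0\}$, $\kappa=2/m$ and
$\Lambda=\{-1,2,3\}$.

In dimension one, $|u|^4$ contributes only functions of the actions to $\Pres$.
The other monomials of $\Pres$ are $\xi_{j_1}\xi_{j_2}\xi_{j_3}\bar\xi_{j_1+j_2+j_3}$
with $j_1j_2+j_2j_3+j_3j_1=0$, and their conjugates. If three of the four indices
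lie in $\Lambda$, we may assume $j_1,j_2\in\Lambda$. Then
$j_3=-j_1j_2/(j_1+j_2)$, which is an integer only when $(j_1,j_2,j_3)$ is a
permutation of $(2,2,-1)$. So $\Lambda$ is closed, and on it
\[
\Pres=3\big(b_2^2b_{-1}\bar b_3+\bar b_2^2\bar b_{-1}b_3\big)
+\beta\Big(\|b\|_0^4-\frac12\sum_j|b_j|^4\Big).
\]

For $\beta=0$, the substitution $(b_{-1},b_2,b_3)=(x,\sqrt2\,x,-\im y)$ turns
\eqref{res} into $\dot x=-6x^2y$, $\dot y=6x^3$. Starting from $(1,0)$, we have
$x^2+y^2=1$ and $y\to1$. Hence $|b_3(T_0)|>1/2$ for some $T_0$, and this persists
for small $\beta$ with the same datum. For $s\ge10$ it follows that
\[
\frac{|b(T_0)|_s}{|b(0)|_s}>\frac{(3/2)^s}{2\sqrt3}>16 .
\]

Here $\theta_J(I_0)=2\beta I_0+O(I_0^2)$, uniformly in $J$. The only tuning
condition, $\lambda_3=2\lambda_2+\lambda_{-1}$, reads
\[
4\beta I^*_0+O\big((I_0^*)^2\big)=D_N,\qquad D_N=v_{3N}-2v_{2N}-v_{-N}.
\]
If $N$ is large and $D_N>0$, it has a solution $0<I_0^*\le CN^{-m}$. The events
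$D_N>0$, for $N_0\le N<3N_0/2$, are independent and have probability $1/2$. By
the Borel--Cantelli lemma, almost surely one of them occurs for every large
$N_0$. Take $a=c\eps$ and $N_0=\lceil a^{-2/m}\rceil$. Lemma \ref{approx} gives a
solution with $\|u(0)\|_s\le\eps$ and $\|u(T)\|_s>2\eps$, where
$T\le C\eps^{-2-4s/m}$.\qed

\appendix
\section{Technical Lemmas}\label{app}

\subsection{Proof of lemma \ref{bracket}}

Fix $s\ge\rho'>\rho$. The multilinear form of $[f,g]$ is a finite linear
combination of terms $\md f(x^0,\dots,Y)$, and of similar terms with $f$ and $g$
exchanged. Here $Y$ is the sequence obtained by evaluating $\md g$ on the
arguments not used in $\md f$, leaving one slot free and reversing the sign of
its index. Apply \eqref{tame} to $g$, once with the pair $(s,\rho')$ and once with
$(\rho',\rho')$. By duality,
\[
\|Y\|_s\le C\sum_l\|x^l\|_s\prod_{i\ne l}\|x^i\|_{\rho'},\qquad
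\|Y\|_{\rho'}\le C\prod_i\|x^i\|_{\rho'},
\]
where $i$ and $l$ run over the arguments of $\md g$. Inserting these bounds in
\eqref{tame} for $f$ gives \eqref{tame} for $[f,g]$.\qed

\subsection{Proof of lemma \ref{height}}

Let $f$ have order $n$. Fix $s\ge\rho'>\rho+t$, and choose $\rho''$ with
$\rho<\rho''<\rho'-t$. Suppose first that each $x^i$ is supported where
$N_i\le\w j<2N_i$, with $N_i$ a power of two. Let $N_0^*\ge N_1^*\ge\dots$ be the
$N_i$ in nonincreasing order. By symmetry we may put the argument of highest
frequency in the first slot of \eqref{tame}, which we use with the pair
$(s+1,\rho'')$. On these supports $h\le2^n\prod_{i\ge2}N^*_i$. Hence
\[
\md{h^tf}(x^0,\dots,x^{n+1})\le C\Big(\frac{N_1^*}{N_0^*}\Big)^{s+1}
\prod_{i\ge2}(N^*_i)^{\rho''+t}\prod_{i\ge0}\|x^i\|_0 .
\]
Assume that $N_1$ is the largest of $N_1,\dots,N_{n+1}$; the other cases are
symmetric. We always have $\prod_{i\ge2}N_i^*\le\prod_{i\ge2}N_i$. The ratio
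$N^*_1/N^*_0$ equals $N_1/N_0$ if $N_0\ge N_1$, and is at most $1$ otherwise. So
the right side is bounded by
\[
C\min\Big(\frac{N_0}{N_1},\frac{N_1}{N_0}\Big)^{\min(1,s)}
\|x^0\|_{-s}\|x^1\|_s\prod_{i\ge2}N_i^{\rho''+t-\rho'}\|x^i\|_{\rho'} .
\]
For general $x^i$, decompose dyadically. The sums over $N_i$, $i\ge2$, converge
because $\rho''+t<\rho'$. The sum over $N_0,N_1$ is at most
$C\|x^0\|_{-s}\|x^1\|_s$ by Schur's test. This is \eqref{tame} for $h^tf$ with the
pair $(s,\rho')$.\qed

\begin{thebibliography}{CKSTT10}

\bibitem[Bam03]{Bam03} D. Bambusi, \emph{Birkhoff normal form for some nonlinear
PDEs}, Comm. Math. Phys. \textbf{234} (2003), 253--283.

\bibitem[BDGS07]{BDGS07} D. Bambusi, J.-M. Delort, B. Gr\'ebert, J. Szeftel,
\emph{Almost global existence for Hamiltonian semilinear Klein--Gordon equations
with small Cauchy data on Zoll manifolds}, Comm. Pure Appl. Math. \textbf{60}
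(2007), 1665--1690.

\bibitem[BG06]{BG06} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for
partial differential equations with tame modulus}, Duke Math. J. \textbf{135}
(2006), 507--567; arXiv:math-ph/0411011.

\bibitem[BeG22a]{BeG22} J. Bernier, B. Gr\'ebert, \emph{Birkhoff normal forms for
Hamiltonian PDEs in their energy space}, J. \'Ec. polytech. Math. \textbf{9}
(2022), 681--745.

\bibitem[BeG22b]{BeG25} J. Bernier, B. Gr\'ebert, \emph{Almost global existence
for some nonlinear Schr\"odinger equations on $\T^d$ in low regularity},
arXiv:2203.05799.

\bibitem[BMP20]{BMP20} L. Biasco, J. E. Massetti, M. Procesi, \emph{An abstract
Birkhoff normal form theorem and exponential type stability of the 1d NLS},
Comm. Math. Phys. \textbf{375} (2020), 2089--2153.

\bibitem[Bou96]{Bou96} J. Bourgain, \emph{Construction of approximative and
almost periodic solutions of perturbed linear Schr\"odinger and wave equations},
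Geom. Funct. Anal. \textbf{6} (1996), 201--230.

\bibitem[Bou00]{Bou00} J. Bourgain, \emph{On diffusion in high-dimensional
Hamiltonian systems and PDE}, J. Anal. Math. \textbf{80} (2000), 1--35.

\bibitem[Bou05]{Bou05} J. Bourgain, \emph{On invariant tori of full dimension for
1D periodic NLS}, J. Funct. Anal. \textbf{229} (2005), 62--94.

\bibitem[Che26]{Che26} X. Chen, \emph{Infinite cascades for the defocusing cubic
nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem[CKSTT10]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka,
T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing
nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

\bibitem[Giu23]{Giu23} F. Giuliani, \emph{Sobolev instability in the cubic NLS
equation with convolution potentials on irrational tori}, arXiv:2308.13468.

\bibitem[Gua14]{Gua14} M. Guardia, \emph{Growth of Sobolev norms in the cubic
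nonlinear Schr\"odinger equation with a convolution potential}, Comm. Math. Phys.
\textbf{329} (2014), 405--434.

\bibitem[KP96]{KP96} S. Kuksin, J. P\"oschel, \emph{Invariant Cantor manifolds of
quasi-periodic oscillations for a nonlinear Schr\"odinger equation}, Ann. of Math.
\textbf{143} (1996), 149--179.

\bibitem[LX24]{LX24} J. Liu, D. Xiang, \emph{A Birkhoff normal form theorem for
partial differential equations on torus}, arXiv:2411.13312.

\bibitem[YL26]{YL26} B. Yu, Y. Li, \emph{Effective stability and sharp logarithmic
time scales for Hamiltonian PDEs on the circle}, arXiv:2610.29307.

\end{thebibliography}

\end{document}
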